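\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}^{n-1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Serrin's problem with an arbitrary nonlinearity]{On Serrin's
overdetermined problem with an arbitrary nonlinearity and the
Berestycki--Caffarelli--Nirenberg conjecture for convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded solutions of
\[
\Delta u+f(u)=0,\ \ u>0\ \ \mbox{in }\Omega\subset\R^n,\qquad
u=0,\ \ |\nabla u|=c>0\ \ \mbox{on }\partial\Omega,
\]
for every locally Lipschitz function $f$ and in every dimension. We prove
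that the conjecture of Berestycki, Caffarelli and Nirenberg is true for convex
domains: $\Omega$ is a half space, a ball or a round cylinder. We also prove
that an epigraph bounded from below must be a half space, and that Serrin's
theorem holds for every domain, a priori unbounded, whose convex hull contains
no line. No sign, monotonicity or nondegeneracy condition is imposed on $f$,
and no uniform regularity is imposed on $\partial\Omega$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$, let $\Omega\neq\R^n$ be a connected open set of class $C^2$, and
let $f$ be locally Lipschitz on $[0,+\infty)$. We consider the overdetermined
problem
\begin{equation}\label{eq}
\left\{\begin{aligned}
&\Delta u+f(u)=0,\quad u>0 &&\mbox{in }\Omega,\\
&u=0,\quad |\nabla u|=c &&\mbox{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
where $c>0$ is a constant. By a solution we always mean a \emph{bounded}
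function $u\in C^2(\overline\Omega)$. Neither its derivatives nor the curvature
of $\partial\Omega$ are assumed to be bounded. When $f(0)\geq0$, the positivity
of $c$ follows from the Hopf lemma.

Serrin \cite{Se} proved that a bounded domain in which \eqref{eq} is solvable
is a ball, whatever the function $f$ (see \cite{PS} for Lipschitz $f$). An
extension to unbounded domains, again for arbitrary $f$, was proposed in
\cite{BCN}.

\medskip
\noindent{\bf Berestycki--Caffarelli--Nirenberg Conjecture.} {\em If
$\R^n\setminus\Omega$ is connected and \eqref{eq} has a solution, then $\Omega$
is a half space, a ball, a cylinder $B^k\times\R^{n-k}$ over a $k$-dimensional
ball, or the complement of a ball or of such a cylinder.}
\medskip

In this generality the conjecture fails. There are counterexamples among
periodic perturbations of a cylinder \cite{Si}, among epigraphs in dimensions
$n\geq9$ \cite{DPW}, and among exterior domains \cite{RRS2}. The question is
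therefore which geometric hypotheses restore it. The known answers for
arbitrary $f$ are confined to dimensions two and three. In higher dimensions
the main result is that of Wang and Wei \cite{WW}, who treat epigraphs when $f$
is of Allen--Cahn type. In this paper we allow every $f$ and every $n$.

Our first result proves the conjecture for convex domains.

\begin{thm}\label{t:convex}
Assume that \eqref{eq} has a solution.
\begin{itemize}
\item[(i)] If $\Omega$ is convex, then up to isometry it is a half space or
$B^k\times\R^{n-k}$ with $1\leq k\leq n$.
\item[(ii)] If $\R^n\setminus\Omega$ is convex and contains balls of
arbitrarily large radius, then $\Omega$ is a half space.
\end{itemize}
\end{thm}

The condition on balls in (ii) is needed, because the counterexamples of
\cite{RRS2} are the exteriors of small perturbations of a ball.

Our second result proves the conjecture for all epigraphs bounded from below.
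We write $x=(x',x_n)$.

\begin{thm}\label{t:epi}
Let $\Omega=\{x_n>\varphi(x')\}$, where $\varphi\in C^2(\R^{n-1})$ is bounded
from below. If \eqref{eq} has a solution $u$, then $\varphi$ is constant and
$u$ depends only on $x_n$.
\end{thm}

The third result weakens the boundedness hypothesis in Serrin's theorem. It
applies for instance to any domain, of any topology, that lies in a solid
paraboloid, a half cylinder or a proper circular cone.

\begin{thm}\label{t:ball}
If the convex hull of $\Omega$ contains no line and \eqref{eq} has a solution,
then $\Omega$ is a ball.
\end{thm}

These three theorems are deduced from a statement about monotone solutions.
Set
\begin{equation}\label{W}
W(t):=\frac{c^2}{2}-\int_0^tf(\tau)\,d\tau,\qquad M:=\sup_\Omega u .
\end{equation}

\begin{thm}\label{t:mono}
Let $u$ be a solution of \eqref{eq} with $\partial u/\partial x_n>0$ in
$\Omega$. Assume that for every $\varepsilon>0$ there is $C_\varepsilon$ such
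that
\begin{equation}\label{floor}
\Omega\subset\{x_n>-\varepsilon|x'|-C_\varepsilon\}.
\end{equation}
Then $W>0$ on $[0,M)$ and $W(M)=W'(M)=0$. Moreover, for some $a\in\R$ we have
$\Omega=\{x_n>a\}$ and $u=g(x_n-a)$, where $g'=\sqrt{2W(g)}$ and $g(0)=0$.
\end{thm}

The monotone solutions of \cite{DPW} show that \eqref{floor} cannot be dropped
when $n\geq9$.

Let us compare these statements with earlier work. For arbitrary $f$, Ros, Ruiz
and Sicbaldi \cite{RRS1} proved that a planar domain with unbounded connected
boundary is a half plane. Farina and Valdinoci \cite{FV} excluded coercive
Lipschitz epigraphs when $n=2$, and when $n=3$ and $f\geq0$. For $f$ of
Allen--Cahn type, Wang and Wei \cite{WW} proved rigidity for Lipschitz
epigraphs in all dimensions and for monotone solutions when $n\leq8$, and they
excluded coercive epigraphs. The closest result to Theorem \ref{t:epi} is due
to Beuvin and Farina \cite{BF}, who build on \cite{BFS}. Under additional
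uniform assumptions on $\varphi$, they obtain its conclusion for general $f$
when $n\leq3$, and for $f$ of Allen--Cahn type in all dimensions. They also
treat some unbounded solutions. We are not aware of earlier versions of
Theorems \ref{t:convex}--\ref{t:mono} for arbitrary $f$ in dimensions $n\geq4$.
We do not treat the case $c=0$, and for general $f$ we do not settle the case
of all Lipschitz epigraphs.

We now describe the proof. In \cite{WW} the potential $W$ is assumed to have a
nondegenerate well at which $u$ settles. For arbitrary $f$ this assumption fails
in two ways.

First, a monotone solution might converge, as $x_n\to+\infty$, to a nonconstant
stable solution in $\R^{n-1}$. Such solutions exist for some $f$ in high
dimensions, so we do not try to classify them. We prove instead that
\[
\int_{\Omega\cap B_R}|\nabla u|^2
\Big(\frac{|\nabla u|}{\partial_nu}\Big)^{\beta}\leq C_\beta R^n
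\qquad\mbox{for every }\beta\geq1,
\]
whereas a nonconstant limit would make the left side at least of order
$R^{\beta+1}$. This is an integral analogue of the gradient estimates for
minimal graphs of Bombieri, De Giorgi and Miranda \cite{BDM} and Korevaar
\cite{Ko}. It starts from the equation for the normal to the level sets, which
also underlies \cite{SZ,FV}. The function $f$ does not appear in that equation.

Second, once the well has been found, it may be degenerate to infinite order
and $f$ may change sign infinitely often near it. Then the flatness theorems
of \cite{Sa,WW} do not apply. We replace them by a pointwise estimate: where
$\partial\Omega$ is touched by a ball of radius $\rho$ contained in $\Omega$,
with a nonhorizontal normal, its mean curvature is $o(1/\rho)$. This is
combined with a measure estimate for contact sets. The use of sliding balls and
contact sets in this context is due to Savin \cite{Sa}.

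We mention two related recent results. Lee \cite{Lee} proved a half space
theorem for entire solutions of the Allen--Cahn equation by combining moving
planes with a flatness theorem. Eichmair and Koerber \cite{EK} showed that
weakly stable solutions of Serrin's torsion problem are balls.

The paper is organized as follows. In Section 2 we move planes without any
uniform regularity of the boundary. Section 3 contains the slope estimate. In
Section 4 we show that a monotone solution solves a one phase free boundary
problem with a nonnegative potential, and that its free boundary is flat at
infinity. Section 5 contains the curvature estimate and the proof of Theorem
\ref{t:mono}. Theorems \ref{t:convex}--\ref{t:ball} are proved in Section 6.

\section{Moving planes}

We write $\Sigma=\partial\Omega$, $K=\R^n\setminus\Omega$ and
$u_n=\partial_nu$. Balls in $\R^{n-1}$ are denoted by $B'$. We extend $u$ by
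zero to $\R^n$. The unit normal to $\Sigma$ pointing into $\Omega$ is $\nu$.
Positive constants $C$ and $c_0$ may change from line to line.

In this section we use only that $u\geq0$ in $\Omega$, not that $u>0$. In the
sense of distributions,
\begin{equation}\label{dist}
\Delta u=W'(u)\chi_\Omega+c\,\HH\lfloor_\Sigma\ \geq-C .
\end{equation}
Set
\[
e(u):=\Big(\frac12|\nabla u|^2+W(u)\Big)\chi_\Omega,\qquad
T:=e(u)I-\nabla u\otimes\nabla u .
\]
The tensor $T$ is divergence free in $\Omega$, and $T\nu=0$ on $\Sigma$ because
$W(0)=c^2/2$. Hence
\begin{equation}\label{stress}
\dv T=0\quad\mbox{in }\R^n .
\end{equation}

\begin{lem}\label{l:lip}
The function $u$ is globally Lipschitz. If $r=\dist(x,\Sigma)\leq1$ is attained
at $p\in\Sigma$, where $x\in\Omega$, then
\begin{equation}\label{poisson}
c+Cr\geq\frac{2}{|\partial B_1|}\int_{\partial B_r(x)}\frac{u(y)}{|y-p|^n}
\,d\HH(y).
\end{equation}
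\end{lem}

\begin{proof}
Let $v\geq0$ be the harmonic function in $B_r(x)$ with boundary values $u$.
Then $|\nabla(u-v)|\leq Cr$. Poisson's formula and Fatou's lemma, applied to
the normal derivative of $v$ at $p$, give \eqref{poisson}. Its right side is at
least $c_0v(x)/r$. Thus $|\nabla v(x)|\leq nv(x)/r\leq C$, and so
$|\nabla u(x)|\leq C$. At points with $r>1$ we use the interior estimate.
\end{proof}

The next lemma takes the place of boundary regularity.

\begin{lem}\label{l:nondeg}
Assume \eqref{floor}, and let $u$ be nondecreasing in $x_n$ in
$\{x_n<\lambda\}$, where $\lambda\leq+\infty$. If $r\leq1$ and
$B_{6r}(z)\subset\{x_n<\lambda\}$, then
\[
|\Omega\cap B_r(z)|\leq Cr^{n-1}\sup_{B_{6r}(z)}u .
\]
\end{lem}

\begin{proof}
Let $S$ be the supremum. We may assume $S\leq r$. Take $\zeta(x')\geq0$
supported in $B'_{2r}(z')$, equal to $1$ on $B'_r(z')$, with
$|\nabla\zeta|\leq C/r$. Let $\psi(x_n)$ be $1$ for $x_n<z_n-r$, $0$ for
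$x_n>z_n+r$, and affine in between. We may test \eqref{stress} with
$\zeta\psi e_n$, because $\Omega$ is bounded below over $B'_{2r}(z')$. With
$Q=B'_{2r}(z')\times(z_n-r,z_n+r)$ we get
\[
\frac1{2r}\int_QT_{nn}\zeta=-\int u_n\,\nabla u\cdot\nabla\zeta\,\psi
\leq Cr^{n-2}S .
\]
In the last step we integrated $u_n\geq0$ along vertical lines. In $Q$ we have
$T_{nn}\geq(c^2/2-CS)\chi_\Omega-|\nabla u|^2$. By \eqref{dist} and
Caccioppoli's inequality, $\int_Q|\nabla u|^2\leq Cr^{n-2}S^2+Cr^nS$. The lemma
follows.
\end{proof}

Let $x^\lambda=(x',2\lambda-x_n)$ and $u^\lambda(x)=u(x^\lambda)$. The following
proposition says that only the geometry of $\Omega$ can stop a moving plane.
The compactness scheme is the one used for half spaces and epigraphs in
\cite{Da,BFS}. Lemma \ref{l:nondeg} excludes the degenerate limits.

\begin{prop}\label{p:planes}
Let $\Omega\subset\{x_n>0\}$ and $0<\lambda_0\leq+\infty$. Assume that
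$x^\lambda\in\Omega$ whenever $x\in\Omega$ and $x_n<\lambda<\lambda_0$. Then
$u\leq u^\lambda$ in $\{x_n<\lambda\}$ for every $\lambda<\lambda_0$.
\end{prop}

\begin{proof}
For $\lambda<\lambda_0$ let $z_\lambda=(u-u^\lambda)_+$ in $\{x_n<\lambda\}$,
and $z_\lambda=0$ elsewhere. This function is bounded and Lipschitz. Where it
is positive, both $u$ and $u^\lambda$ solve the equation. Hence
$\Delta z_\lambda+Cz_\lambda\geq0$ in $\R^n$. Apply the local maximum principle
at a point where $z_\lambda$ exceeds half of its supremum. We find $\delta>0$,
independent of $\lambda$, such that if $z_\lambda\not\equiv0$ then
$\{z_\lambda>0\}$ has measure at least $\delta$ in some unit ball. In
particular $z_\lambda\equiv0$ for small $\lambda$.

Let $\lambda_*$ be the largest number in $(0,\lambda_0]$ such that
$z_\lambda\equiv0$ for all $\lambda<\lambda_*$. Suppose $\lambda_*<\lambda_0$.
Then $z_{\lambda_*}\equiv0$, and $u$ is nondecreasing in $x_n$ in
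$\{x_n<\lambda_*\}$. There are $\lambda_j\downarrow\lambda_*$, horizontal
translates $u_j$ of $u$ with domains $\Omega_j$, and a fixed ball $B$, such that
\[
A_j:=B\cap\{x_n<\lambda_j\}\cap\{u_j>u_j^{\lambda_j}\}\subset\Omega_j,\qquad
|A_j|\geq\delta .
\]
Along a subsequence, $u_j\to U$ locally uniformly, and
$\chi_{A_j}\rightharpoonup\chi'$ and $\chi_{\Omega_j}\rightharpoonup\chi$
weakly-$*$. We have $\chi'\leq\chi$ and $\chi'\not\equiv0$. In $\{U>0\}$ the
function $U$ solves the equation and $\chi=1$. Put $U^*=U^{\lambda_*}$, so that
$U\leq U^*$ in $\{x_n<\lambda_*\}$. For $z_n<\lambda_*$, Lemma \ref{l:nondeg}
shows that
\begin{equation}\label{dens0}
U(x)=o(|x-z|)\ \mbox{ as }x\to z\quad\Longrightarrow\quad
\int_{B_r(z)}\chi=o(r^n).
\end{equation}
By Rademacher's theorem, $\chi=0$ a.e. in $\{U=0\}\cap\{x_n<\lambda_*\}$. Also
$\chi'=0$ a.e. in $\{x_n>\lambda_*\}$ and in $\{U<U^*\}$. Hence there is a point
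$x_0\in\{x_n<\lambda_*\}$ with $U(x_0)=U^*(x_0)>0$.

Let $G$ be the component of $\{U>0\}\cap\{x_n<\lambda_*\}$ containing $x_0$. The
strong maximum principle gives $U=U^*$ in $G$. Let $z$ be the highest zero of
$U$ on the vertical ray below $x_0$. Then $z\in\partial G$ and $U^*(z)=0$. Take
$y=z+te_n\in G$ with $t>0$ so small that $\mu:=\lambda_*+t/2<\lambda_0$. A fixed
ball around $y$ lies in $\Omega_j$ for large $j$. So does its reflection in
$\{x_n=\mu\}$, which is a ball around $z^{\lambda_*}$. Therefore $U^*$ is a
nonnegative $C^2$ solution in a neighborhood of $z$. It vanishes at $z$, but
not identically. The strong maximum principle forces $f(0)<0$. Near $z$ we have
\[
0\leq U\leq U^*\leq C|x-z|^2,\qquad|\nabla U^*|\leq C|x-z| .
\]
By \eqref{dens0}, the set $G$ has density zero at $z$.

On the other hand, $\Delta U\geq|f(0)|/2$ in $G$ near $z$, and $U=0$ on
$\partial G$ near $z$. For $y\in G$ close to $z$, apply the maximum principle
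to $U-|f(0)||x-y|^2/(4n)$ in $G\cap B_r(y)$. It gives
$\sup_{G\cap B_{2r}(z)}U\geq c_0r^2$ for small $r$. Since $|\nabla U|\leq Cr$ in
$G\cap B_{3r}(z)$, the set $G\cap B_{3r}(z)$ contains a ball of radius $c_0r$.
This is a contradiction.
\end{proof}

\begin{coro}\label{c:mono}
If $\lambda_0=+\infty$ in Proposition \ref{p:planes}, then $u_n>0$ in $\Omega$.
\end{coro}

\begin{proof}
We have $u_n\geq0$ and $|\Delta u_n|\leq Cu_n$ a.e. in $\Omega$. Also
$u_n\not\equiv0$, since $u$ vanishes in $\{x_n<0\}$ but not identically. The
strong maximum principle applies.
\end{proof}

\section{A slope estimate}

From here to the end of Section 5, $u$ satisfies the hypotheses of Theorem
\ref{t:mono}. In particular $\Omega+te_n\subset\Omega$ for $t>0$. Set
\[
q=|\nabla u|>0,\qquad \nu=\nabla u/q,\qquad H=\dv\nu\qquad
\mbox{in }\overline\Omega .
\]
On $\Sigma$, $\nu$ is the normal defined before and $H$ is the mean curvature.
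For a vector $X$ we write $X_\nu=X\cdot\nu$ and $X^T=X-X_\nu\nu$.

Since $f$ is locally Lipschitz, $u\in W^{3,n}_{loc}(\Omega)$, and
$\Delta\nabla u$ is parallel to $\nabla u$ a.e. It follows that
\begin{equation}\label{nu}
\dv(q^2\nabla\nu_i)=-q^2|\nabla\nu|^2\nu_i\quad\mbox{in }\Omega,\qquad
\partial_\nu\nu=0\quad\mbox{on }\Sigma .
\end{equation}
The boundary condition holds because $\partial_\nu\nu=(\nabla q)^T/q$ and $q$ is
constant on $\Sigma$. By \eqref{nu} and the Hopf lemma, $\nu_n>0$ on
$\overline\Omega$. The tensor $S=q^2(I-\nu\otimes\nu)$ satisfies $S\nu=0$ and
\begin{equation}\label{S}
\dv S=D^2u\,\nabla u-\Delta u\,\nabla u=q^2(\partial_\nu\nu-H\nu).
\end{equation}

\begin{prop}\label{p:slope}
For every $\beta\geq1$ there is $C_\beta$ such that, for all large $R$,
\[
\int_{\Omega\cap B_R}q^2\nu_n^{-\beta}\leq C_\beta R^n .
\]
\end{prop}

\begin{proof}
Let $N=2(\beta+1)$ and $L=2R$. For $A\geq4$, to be chosen, set
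\[
\vartheta=1-\frac{x_n}{L}-\frac{|x'|^2}{A^2L^2},\qquad\omega=\vartheta_+^N .
\]
Use \eqref{floor} with $\varepsilon=1/(2A)$ and take $L\geq C_\varepsilon$. Then
in $\Omega\cap\{\vartheta>0\}$ we have $|x'|\leq2AL$, $|x_n|\leq2L$ and
$\vartheta\leq3$. On this bounded set define
\[
\Psi=\nu_n^{-\beta},\qquad X=\nabla\log\Psi,\qquad Y=-\nabla\log\omega,\qquad
d\mu=q^2\Psi\omega\,dx .
\]
Note that $Y_n=N/(L\vartheta)$ and $|Y'|\leq4Y_n/A$. Put $E=(\nu_n+4/A)Y_n$. Then
$|Y_\nu|$, $|Y'|$ and $\nu_nY_n$ are all at most $E$. In the next three displays
the constants $C$ depend only on $n$.

By \eqref{nu},
$\dv(q^2\nabla\Psi)=q^2\Psi\big(\beta|\nabla\nu|^2+(1+1/\beta)|X|^2\big)$ in
$\Omega$, and $\partial_\nu\Psi=0$ on $\Sigma$. Testing with $\omega$ gives
\[
\int\Big(\beta|\nabla\nu|^2+\Big(1+\frac1\beta\Big)|X|^2-X\cdot Y\Big)d\mu=0 .
\]
Since $(1+1/\beta)|X^T|^2\geq2X^T\cdot Y^T-(1-2/N)|Y^T|^2$, we deduce
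\begin{equation}\label{first}
\int\Big(X^T\cdot Y^T-\Big(1-\frac2N\Big)|Y^T|^2+|\nabla\nu|^2+X_\nu^2
-E|X_\nu|\Big)d\mu\leq0 .
\end{equation}

Next, $\int_\Omega\dv(\Psi S\nabla\omega)=0$ because $S\nu=0$. By \eqref{S}, this
reads
\begin{equation}\label{second}
\int X^T\cdot Y^Td\mu=\int\Big(\frac{(I-\nu\otimes\nu):D^2\omega}{\omega}
-(\partial_\nu\nu-H\nu)\cdot Y\Big)d\mu .
\end{equation}
We have $D^2\omega/\omega=(1-1/N)Y\otimes Y+ND^2\vartheta/\vartheta$. So the first
term on the right of \eqref{second} is at least $(1-1/N)|Y^T|^2-CE^2$. For the
second term we use $\partial_\nu\nu_n=-\nu_nX_\nu/\beta$, which gives
$|(\partial_\nu\nu-H\nu)\cdot Y|\leq E(|X_\nu|+C|\nabla\nu|)$.

Insert \eqref{second} into \eqref{first}, and absorb the terms containing
$X_\nu$ and $\nabla\nu$ by Young's inequality. As $|Y^T|^2\geq Y_n^2-E^2$, we
obtain, with $C_1=C_1(n)$,
\[
\int\Big(\frac1N-C_1\Big(\nu_n+\frac4A\Big)^2\Big)Y_n^2\,d\mu\leq0 .
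\]
Fix $A$ so large that $C_1(8/A)^2\leq1/(2N)$. The bracket is at least $1/(2N)$
where $\nu_n\leq4/A$. Where $\nu_n>4/A$, the function $\Psi$ is bounded.
Therefore
\[
\int_\Omega q^2\Psi\vartheta_+^{N-2}\leq
C_\beta\int_\Omega q^2\vartheta_+^{N-2}\leq C_\beta L^n ,
\]
by Lemma \ref{l:lip}. Finally, $\vartheta\geq1/4$ in $B_R$.
\end{proof}

\begin{coro}\label{c:limit}
$\Omega=\{x_n>\varphi(x')\}$ with $\varphi\in C^2(\R^{n-1})$. Moreover $u<M$,
$u(\cdot+te_n)\to M$ locally uniformly as $t\to+\infty$, and $f(M)=0$.
\end{coro}

\begin{proof}
The limit $\bar u(x')=\lim_{x_n\to+\infty}u(x',x_n)$ is Lipschitz on $\R^{n-1}$.
The convergence is locally $C^2$ in $\{\bar u>0\}$. If $\bar u$ is not constant,
there is a ball $B'\Subset\{\bar u>0\}$ in which $|\nabla\bar u|\geq2\delta>0$.
For large $R$ we then have $q\geq\delta$ in $Q=B'\times(R/4,R/2)$, while
$\int_Qu_n\leq M|B'|$. By Jensen's inequality,
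\[
\int_Qq^2\nu_n^{-\beta}\geq\delta^{\beta+2}\int_Qu_n^{-\beta}
\geq c_0R^{\beta+1}.
\]
For $\beta=n$ this contradicts Proposition \ref{p:slope}. Hence
$\bar u\equiv M$ and $f(M)=0$. Every vertical line meets $\Omega$ in a half
line, and $\varphi$ is $C^2$ because $\nu_n>0$ on $\Sigma$.
\end{proof}

\section{One phase free boundary problem}

We first recall the sliding method. Let $v\in C^{1,1}(\overline{B_\rho})$ satisfy
\begin{equation}\label{sub}
v\geq0,\quad\Delta v\geq W'(v)\ \mbox{ in }B_\rho,\qquad
v=0\ \mbox{ on }\partial B_\rho .
\end{equation}
By the strong maximum principle, the set of $z$ such that $u>v(\cdot-z)$ on
$\overline{B_\rho(z)}$ is open and closed in
\[
Z_\rho:=\{z:\dist(z,K)>\rho\}.
\]
Moving $z$ upward and using Corollary \ref{c:limit}, we obtain the following.

\begin{lem}\label{l:slide}
If $v$ satisfies \eqref{sub} and $\max v<M$, then $u\geq v(\cdot-z)$ in every
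ball $B_\rho(z)\subset\Omega$.
\end{lem}

The next lemma identifies the Neumann constant. It follows the idea of
\cite[Theorem 1.5]{WW}, with barriers that are available for every $f$.

\begin{lem}\label{l:W}
$\min_{[0,M]}W=0$.
\end{lem}

\begin{proof}
Suppose $W(t_1)<0$ for some $t_1<M$. By Sard's lemma there are small
$\mu,\delta>0$ such that $W_1(t)=W(t)+\mu+\delta t$ is negative at $t_1$ and its
first zero $t_2$ is simple. The solution of $\gamma'=\sqrt{2W_1(\gamma)}$,
$\gamma(0)=0$, reaches $t_2$ in finite time. Continue it by the constant $t_2$.
We have $\gamma''=W'(\gamma)+\delta$ before that time, and $W'(t_2)<0$. So
$v=\gamma(\rho-|x|)$ satisfies \eqref{sub} for large $\rho$. Apply Lemma
\ref{l:slide} in a ball touching $\Sigma$. At the touching point we get
$c\geq\gamma'(0)>c$, which is absurd.

Now suppose $W>0$ on $[0,M]$. For small $\mu,\delta>0$ the function
$W_2(t)=W(t)-\mu-\delta t$ is positive on $[0,M]$. The solution of
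$\gamma'=\sqrt{2W_2(\gamma)}$, $\gamma(0)=0$, reaches $M$ at a finite time
$\ell$. Let $w=\gamma(|x-z|-\rho)$ in the annulus
$\rho\leq|x-z|\leq\rho+\ell$, with $w=0$ inside and $w=M$ outside. For large
$\rho$ we have $\Delta w<W'(w)$ in the annulus. If $z$ is low enough, then $w>u$
on $\overline\Omega$. Raise $z$ until $w$ first touches $u$ at a point of
$\overline\Omega$. This point is not in $\Omega$, since $0<u<M$ there and $w$ is
a strict supersolution in the annulus. So it lies on
$\Sigma\cap\partial B_\rho(z)$, and $c\leq\gamma'(0)<c$.
\end{proof}

The following inequality is due to Modica \cite{Mo} for entire solutions. For
overdetermined problems see \cite{WW}, and \cite{RSW} for general $f\in C^1$.
We include a proof because $f$ is only Lipschitz.

\begin{prop}[Modica inequality]\label{p:modica}
$|\nabla u|^2\leq2W(u)$ in $\Omega$.
\end{prop}

\begin{proof}
The function $P=|\nabla u|^2-2W(u)$ belongs to $W^{2,n}_{loc}(\Omega)$. It
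satisfies $\Delta P=2|D^2u|^2-2W'(u)^2$ and
$D^2u\,\nabla u=\frac12\nabla P+W'(u)\nabla u$. Hence
\begin{equation}\label{P}
|\nabla u|^2\Delta P\geq2W'(u)\nabla u\cdot\nabla P .
\end{equation}
Suppose $\delta=\sup P>0$. Take $x_j\in\Omega$ with $P(x_j)\to\delta$, and let
$r_j=\dist(x_j,\Sigma)$. We pass to subsequences without further mention.

If $r_j\geq c_0$, then $u(x_j+\cdot)\to U$, and the function $P$ of $U$ attains
its maximum $\delta$ at $0$. Since $W\geq0$, we have $\nabla U\neq0$ wherever
$P=\delta$. In particular $U(0)>0$. By \eqref{P} and the strong maximum
principle, $P\equiv\delta$ on a component of $\{U>0\}$. There
$|\nabla U|^2\geq\delta$, so $U$ is unbounded along a gradient line. This is
impossible.

If $r_j\to0$, then $u(x_j+r_jx)/r_j\to U$, where $U\geq0$ is harmonic in $B_1$
and vanishes at some $p\in\partial B_1$. Moreover $|\nabla U|^2\leq c^2+\delta$,
with equality at $0$. Hence $U=\sqrt{c^2+\delta}\,(1-x\cdot p)$ in $B_1$.
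Passing to the limit in \eqref{poisson} by Fatou's lemma gives
$c\geq\sqrt{c^2+\delta}$, a contradiction.
\end{proof}

Since $\nabla u\neq0$ in $\Omega$, Lemma \ref{l:W} and Proposition
\ref{p:modica} give
\begin{equation}\label{well}
W>0\ \mbox{ on }[0,M),\qquad W(M)=W'(M)=0 .
\end{equation}
Extended by zero beyond $M$, $W$ is a nonnegative $C^{1,1}$ function. So
$|W'|^2\leq CW$ on $[0,M]$. Consequently the solution of $g'=\sqrt{2W(g)}$,
$g(0)=0$, is a bijection from $[0,+\infty)$ to $[0,M)$, and $\kappa:=g''/g'$ is
bounded and locally Lipschitz. Define
\[
m=(g')^2,\qquad\sigma(s)=\int_s^{+\infty}m=\int_{g(s)}^M\sqrt{2W}.
\]
Since $m'=2\kappa m$, we have
\begin{equation}\label{sigma}
\sigma\geq c_0m .
\end{equation}
By Proposition \ref{p:modica}, the function $d=g^{-1}(u)$ is $1$-Lipschitz in
$\R^n$. It satisfies
\begin{equation}\label{d}
\Delta d=\kappa(d)(1-|\nabla d|^2)\ \mbox{ in }\Omega,\qquad
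|\nabla d|=1\ \mbox{ on }\Sigma .
\end{equation}

\begin{lem}\label{l:dens}
$H\geq0$ on $\Sigma$. For $x\in\overline\Omega$ and $r>0$,
\[
\HH(\Sigma\cap B_r(x))\leq Cr^{n-1},\qquad|\Omega\cap B_r(x)|\geq c_0r^n .
\]
If $r\leq1$, then also $\sup_{B_r(x)}u\geq c_0r$.
\end{lem}

\begin{proof}
On $\Sigma$ we have $\Delta d=0$, so $H=-\partial_{\nu\nu}d$. This is
nonnegative because $|\nabla d|$ is maximal on $\Sigma$. Extend $\nu|_\Sigma$
to $\R^n$ independently of $x_n$. The extension has nonnegative divergence.
Integrating over $\Omega\cap B_r(x)$, we get for a.e. $r$
\[
\HH(\Sigma\cap B_r(x))\leq\HH(\Omega\cap\partial B_r(x)).
\]
This gives the area bound. With the isoperimetric inequality it also gives
$v^{(n-1)/n}\leq Cv'$ for $v(r)=|\Omega\cap B_r(x)|>0$, and hence the volume
bound. The last claim now follows from Lemma \ref{l:nondeg}.
\end{proof}

\begin{prop}\label{p:flat}
$\varphi(x')=o(|x'|)$ as $|x'|\to+\infty$.
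\end{prop}

\begin{proof}
Let $R_j\to+\infty$ and $\varphi_j(y)=\varphi(R_jy)/R_j$. We show that
$\varphi_j\to0$ locally uniformly along a subsequence. We know that
$\varphi_j(0)\to0$, and by \eqref{floor} that $\varphi_j\geq-o(1)$ locally
uniformly.

{\em Step 1.} We claim that $\inf_{B'}\varphi_j\to0$ for every ball
$B'=B'_r(y_0)$. Otherwise $\varphi_j\geq\delta>0$ on $B'$ along a subsequence,
and $|y_0|\geq r$. Let
\[
\psi=\varepsilon\big(e^{-a|y-y_0|^2}-e^{-4a|y_0|^2}\big).
\]
For $a$ large and then $\varepsilon$ small, $\psi\leq\delta$ and $\psi$ is a
strict subsolution of the minimal surface equation in
$r\leq|y-y_0|\leq2|y_0|$. Since $H\geq0$, each $\varphi_j$ is a supersolution.
By comparison $\varphi_j(0)\geq\psi(0)-o(1)$, a contradiction.

Thus every point of $\{x_n>0\}$ is a limit of points of $\Omega/R_j$. By the
area bound in Lemma \ref{l:dens}, a subsequence of $K/R_j$ converges in
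$L^1_{loc}$ to a set $F$. By the volume bound, $F$ has no point of density one
in $\{x_n>0\}$. So $|F\cap\{x_n>0\}|=0$.

{\em Step 2.} We use the energy estimate of Ambrosio and Cabr\'e \cite{AC}. For
$\zeta\in C^1_c(\R^n)$, \eqref{stress} gives
\[
\frac{d}{dt}\int e(u)(x+te_n)\zeta(x)\,dx
=-\int(u_n\nabla u)(x+te_n)\cdot\nabla\zeta(x)\,dx .
\]
Integrate over $t\in(0,+\infty)$, using $u_n\geq0$, Corollary \ref{c:limit} and
$W(M)=0$. We get $\int e(u)\zeta\leq C\int(M-u)|\nabla\zeta|$, and hence
\begin{equation}\label{energy}
\int_{B_r(x)}e(u)\leq\frac Cr\int_{B_{2r}(x)}(M-u)\leq Cr^{n-1}.
\end{equation}
By \eqref{energy}, \eqref{well} and Step 1, $u(R_j\,\cdot)\to M$ in
$L^1_{loc}(\{x_n>0\})$.

{\em Step 3.} If $\varphi_j$ does not tend to zero locally uniformly, then by
continuity there are $p_j\in\Sigma$ such that a subsequence of $p_j/R_j$
converges to a point of height $3\delta>0$. By Step 2 and the first inequality
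in \eqref{energy},
\[
\int_{B_{\delta R_j}(p_j)}e(u)=o(R_j^{n-1}).
\]
On the other hand, \eqref{stress} and Proposition \ref{p:modica} give the
monotonicity formula
\[
\frac d{dr}\Big(r^{1-n}\int_{B_r(p_j)}e(u)\Big)
=r^{1-n}\int_{\partial B_r(p_j)}|\partial_ru|^2
+r^{-n}\int_{\Omega\cap B_r(p_j)}\Big(W(u)-\frac{|\nabla u|^2}{2}\Big)\geq0 .
\]
Moreover $\int_{B_1(p_j)}e(u)\geq c_0$, by Lemmas \ref{l:lip} and \ref{l:dens}
and since $W(0)>0$. This is a contradiction.
\end{proof}

We end this section with a sharp barrier. Its construction uses only
\eqref{well}.

\begin{lem}\label{l:radial}
For large $\rho$ there is a solution $V_\rho=g(D_\rho(\rho-|x|))$ of
$\Delta V=W'(V)$ in $B_\rho$, with $0<V_\rho<M$ in $B_\rho$ and $V_\rho=0$ on
$\partial B_\rho$. Locally uniformly in $s\geq0$, as $\rho\to+\infty$,
\begin{equation}\label{D}
0\leq\rho\big(s-D_\rho(s)\big)\leq2n\int_0^s\frac{\sigma}{m}+o(1).
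\end{equation}
\end{lem}

\begin{proof}
Minimize $J(v,B_\rho)=\int_{B_\rho}\frac12|\nabla v|^2+W(v)$ over
$v\in H^1_0(B_\rho)$ with $0\leq v\leq M$. By Schwarz symmetrization there is a
radially nonincreasing minimizer $V$. It is $C^1$. Since $W'(M)=0$, it solves
the equation in $\{V>0\}=B_{r_0}$, and $V<M$ by the strong maximum principle.

Let $0<r\leq\rho$ and write $V(r)=g(D)$. Comparison with $g(D+r-|x|)$ in $B_r$
gives $J(V,B_r)\leq\sigma(D)|\partial B_r|$. For $r\leq r_0$, the Pohozaev
identity states that
\[
r|\partial B_r|\Big(W(V(r))-\frac12V'(r)^2\Big)
=\int_{B_r}\Big(\frac{n-2}2|\nabla V|^2+nW(V)\Big).
\]
Therefore
\begin{equation}\label{poh}
0\leq W(V(r))-\frac12V'(r)^2\leq\frac{n\sigma(D)}{r}.
\end{equation}
If $r_0<\rho$, then $V'(r_0)=0$, and \eqref{poh} bounds $r_0$ independently of
$\rho$. For large $\rho$ this is incompatible with
$W(0)|B_\rho\setminus B_{r_0}|\leq J(V,B_\rho)\leq\sigma(0)|\partial B_\rho|$.
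So $r_0=\rho$. Since $D_\rho'\geq0$, \eqref{poh} now gives
\[
0\leq1-D_\rho'(s)\leq1-D_\rho'(s)^2\leq
\frac{2n}{\rho-s}\,\frac{\sigma}{m}(D_\rho(s)),\qquad D_\rho(0)=0 .
\]
Integration yields \eqref{D}.
\end{proof}

\section{Flatness of the free boundary}

We begin with a Liouville theorem for the linearization of \eqref{d}. Points
are written $(y,s)\in\R^{n-1}\times\R$. The representation of positive
solutions by exponentials goes back to Agmon \cite{Ag}.

\begin{lem}\label{l:liouville}
Let $\eta\in C^2(\{s\geq0\})$ satisfy
\[
\Delta\eta+2\kappa(s)\eta_s=0,\quad\eta_s\geq0\quad\mbox{in }\{s>0\},\qquad
\eta_s=0\quad\mbox{on }\{s=0\}.
\]
If $\eta(0,s)-\eta(0,0)\leq C\int_0^s\sigma/m$ for all $s>0$, then
$\eta_s\equiv0$.
\end{lem}

\begin{proof}
The function $\xi=m\eta_s$ is a nonnegative solution of
\begin{equation}\label{xi}
\Delta\xi-2\kappa(s)\xi_s=0\ \mbox{ in }\{s>0\},\qquad\xi=0\ \mbox{ on }\{s=0\}.
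\end{equation}
Suppose $\xi\not\equiv0$. Recall that $\kappa$ is bounded. By the interior and
boundary Harnack inequalities, the positive solutions of \eqref{xi} with value
$1$ at $(0,1)$ form a compact convex set for locally uniform convergence. For
the same reason, each horizontal translate of such a solution is bounded by a
multiple of it. An extreme point is therefore proportional to all its
horizontal translates. So it has the form $e^{a\cdot y}\psi(s)$, where
\[
(\psi'/m)'=-|a|^2\psi/m,\qquad\psi(0)=0,\qquad\psi>0\ \mbox{ for }s>0 .
\]
By Choquet's theorem, $\xi$ is a positive multiple of an average of such
functions.

We claim that $\psi/\sigma\to+\infty$ as $s\to+\infty$ for each of them. If
$a=0$, then $\psi$ is a multiple of $\int_0^sm$ and the claim is clear. Let
$a\neq0$ and $Z=\psi+\sigma\psi'/m$. Then
\[
(\psi/\sigma)'=mZ/\sigma^2,\qquad Z'=-|a|^2\sigma\psi/m\leq0 .
\]
Since $\int^{\infty}m/\sigma^2=+\infty$ and $\psi>0$, we must have $Z\geq0$.
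Hence $\psi/\sigma$ is nondecreasing and $\psi/\sigma\geq-\psi'/m$. By
\eqref{sigma}, $(-\psi'/m)'=|a|^2(\psi/\sigma)(\sigma/m)$ has a positive lower
bound for $s\geq1$. The claim follows.

By Fatou's lemma, $\xi(0,s)/\sigma(s)\to+\infty$. But
$\eta(0,s)-\eta(0,0)=\int_0^s\xi(0,\cdot)/m$, and $\int^\infty\sigma/m=+\infty$
by \eqref{sigma}. This contradicts the assumed bound.
\end{proof}

We shall use De Silva's theorem \cite{DS}: there is $\bar\varepsilon>0$ with the
following property. Suppose that $v\geq0$ satisfies
$|\Delta v|\leq\bar\varepsilon$ in $\{v>0\}\cap B_1$ with continuous right hand
side, that $|\nabla v|=1$ on its free boundary, and that
$(s-\bar\varepsilon)_+\leq v\leq(s+\bar\varepsilon)_+$ in $B_1$. Then the free
boundary is a $C^{1,\alpha}$ graph in $B_{1/2}$, with universal estimates. For
Lipschitz $f$, the hodograph transform \cite{KN} and Schauder theory improve
this to $C^{2,\alpha}$ estimates for the free boundary and for the solution up
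to it.

\begin{prop}\label{p:curv}
Let $p_j\in\Sigma$ and $\rho_j\to+\infty$. Assume that $\nu_n(p_j)\geq1/2$ and
$B_{\rho_j}(p_j+\rho_j\nu(p_j))\subset\Omega$. Then $\rho_jH(p_j)\to0$.
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence. Choose orthonormal coordinates
$(y,s)$ in which $p_j=0$ and $\nu(p_j)=e_s$, the unit vector of the $s$-axis.
Denote by $u_j,d_j,\Omega_j,\Sigma_j$ the objects in these coordinates. By
Lemmas \ref{l:slide} and \ref{l:radial}, and since $d_j$ is $1$-Lipschitz,
\begin{equation}\label{squeeze}
D_{\rho_j}\big(\rho_j-|x-\rho_je_s|\big)\leq d_j(x)\leq|x|\qquad
\mbox{in }B_{\rho_j}(\rho_je_s).
\end{equation}

{\em Step 1: regularity.} Let $u_j\to U$. By \eqref{squeeze}, $U\geq g(s)$ in
$\{s>0\}$, with equality on the axis. So $U=g(s)$ in $\{s>0\}$ by the strong
maximum principle. The function $U$ is nondecreasing in a direction with
positive $s$-component, hence $U=0$ in $\{s\leq0\}$. By the last claim of Lemma
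\ref{l:dens}, $\Omega_j\subset\{s>-o(1)\}$ on compact sets. Thus De Silva's
theorem applies, after rescaling, in balls of a small fixed radius centered on
$\{s=0\}$. On compact sets, $\Sigma_j$ is a graph over $\{s=0\}$, and $\Sigma_j$
and $d_j|_{\overline\Omega_j}$ are bounded in $C^{2,\alpha}$. They converge to
$\{s=0\}$ and to $s$ respectively.

{\em Step 2: linearization.} Let $\eta_j=\rho_j(s-d_j)$ and
$b_j=e_s+\nabla d_j$. Then $\rho_j(1-|\nabla d_j|^2)=b_j\cdot\nabla\eta_j$, so
\eqref{d} becomes
\[
\Delta\eta_j+\kappa(d_j)\,b_j\cdot\nabla\eta_j=0\ \mbox{ in }\Omega_j,\qquad
b_j\cdot\nabla\eta_j=0\ \mbox{ on }\Sigma_j .
\]
Also $\eta_j(0)=0$ and $\partial_s\eta_j\geq0$. By \eqref{squeeze} and \eqref{D},
$\eta_j$ is bounded above on compact subsets of $\{s\geq1\}$. By monotonicity in
$s$, it is bounded above on every compact set. Since $b_j\to2e_s$ in $C^1$, the
boundary condition is uniformly oblique. The Harnack inequality up to the
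boundary for oblique derivative problems \cite{BCN0,Li}, applied to $C-\eta_j$,
shows that $\eta_j$ is locally bounded. By the Schauder estimates, it is
locally bounded in $C^{2,\alpha}$ up to $\Sigma_j$.

A limit $\eta$ satisfies the hypotheses of Lemma \ref{l:liouville}. The bound on
the axis comes from \eqref{squeeze} and \eqref{D}. Hence $\eta_s\equiv0$, and so
$\Delta_y\eta\equiv0$. Since $\nabla d_j(0)=e_s$,
\[
\rho_jH(p_j)=\rho_j\Delta_yd_j(0)=-\Delta_y\eta_j(0)\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mono}]
We first show that $\varphi$ is affine. Let
\[
\varepsilon(R)=\frac1R\min_{\ell\ \mathrm{affine}}\ \sup_{B'_R}|\varphi-\ell| .
\]
By Proposition \ref{p:flat}, $\varepsilon(R)\to0$ as $R\to+\infty$. Suppose that
$\varphi$ is not affine. Then we can choose $R_j\to+\infty$ such that
$\varepsilon_j:=\varepsilon(R_j)>0$ and $\varepsilon(R)\leq2\varepsilon_j$ for all
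$R\geq R_j$. Let $\ell_j$ be optimal at scale $R_j$. By Proposition
\ref{p:flat}, $\nabla\ell_j\to0$. Define
\[
h_j(y)=\frac{(\varphi-\ell_j)(R_jy)}{\varepsilon_jR_j}.
\]
Comparing the optimal affine functions at consecutive dyadic scales, we get
\begin{equation}\label{growth}
|h_j(y)|\leq C(1+|y|)^{3/2}\ \mbox{ in }\R^{n-1},\qquad
\min_{\ell\ \mathrm{affine}}\ \sup_{B'_1}|h_j-\ell|=1 .
\end{equation}

{\em Step 1: contact points.} Let $y_j$ be bounded, let $r>0$, and let $\psi_j$
be bounded in $C^2(B'_r(y_j))$. We claim that
\begin{equation}\label{touch}
\begin{aligned}
&\Delta h_j(y_j)\geq-o(1)&&\mbox{if $\psi_j$ touches $h_j$ from above at $y_j$,}\\
&\Delta h_j(y_j)\leq o(1)&&\mbox{if $\psi_j$ touches $h_j$ from below at $y_j$.}
\end{aligned}
\end{equation}
Let $p_j$ be the point of $\Sigma$ over $R_jy_j$. In both cases
$\nabla\varphi(R_jy_j)\to0$, so
\[
-\frac{R_j}{\varepsilon_j}H(p_j)=A_j:D^2h_j(y_j),\qquad A_j\to I .
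\]
In the second case, $D^2h_j(y_j)\geq-CI$ and $H(p_j)\geq0$. Hence $D^2h_j(y_j)$
is bounded and the claim follows. In the first case, \eqref{growth} gives a
constant $\Lambda$ such that
\[
h_j(y)\leq h_j(y_j)+\nabla h_j(y_j)\cdot(y-y_j)+\Lambda|y-y_j|^2
\qquad\mbox{for all }y .
\]
Therefore the ball of radius $R_j/(2\Lambda\varepsilon_j)$ tangent to $\Sigma$
at $p_j$ from above lies in $\Omega$. Proposition \ref{p:curv} gives
$A_j:D^2h_j(y_j)\to0$. Since $D^2h_j(y_j)\leq CI$, we conclude as before.

Along a subsequence, the graphs of $h_j$ converge locally in the Hausdorff
sense to a closed set $\Gamma$. Let $\overline h(y)$ and $\underline h(y)$ be the
heights of the highest and the lowest point of $\Gamma$ over $y$. These
functions are upper and lower semicontinuous respectively. By \eqref{touch},
$\overline h$ is subharmonic and $\underline h$ is superharmonic in the
viscosity sense, hence also in the usual sense.

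{\em Step 2: $\overline h=\underline h$ a.e.} Fix $R>0$ and $t\in(0,1)$. Let
$\mathcal C_j^\pm$ be the set of points at which
\[
y\mapsto\pm h_j(y)-\frac{|y-z|^2}{2t}
\]
attains its maximum over $\R^{n-1}$, for some $z\in\overline{B'_R}$. By
\eqref{growth}, the sets $\mathcal C_j^\pm$ are compact and lie in
$B'_{R+C\sqrt t}$, with $C=C(R)$. The maps $y\mapsto y\mp t\nabla h_j(y)$ send
$\mathcal C_j^\pm$ onto $\overline{B'_R}$. On $\mathcal C_j^\pm$ we have
$I\mp tD^2h_j\geq0$, and by \eqref{touch}
\[
\det(I\mp tD^2h_j)\leq\Big(1\mp\frac{t\Delta h_j}{n-1}\Big)^{n-1}\leq1+o(1)
\]
uniformly. The area formula gives $|\mathcal C_j^\pm|\geq|B'_R|-o(1)$. So the set
$G_j=\mathcal C_j^+\cap\mathcal C_j^-$ satisfies
$|B'_R\setminus G_j|\leq C\sqrt t+o(1)$.

At $y\in G_j$, the function $h_j$ is trapped between two paraboloids. Thus
$|h_j(y')-h_j(y)|\leq C(R,t)|y'-y|$ for $|y'-y|\leq1$. If $y\in G_j$ for
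infinitely many $j$, it follows that $\overline h(y)=\underline h(y)$. Hence
$|B'_R\cap\{\overline h>\underline h\}|\leq C\sqrt t$. Let $t\to0$.

{\em Step 3: conclusion.} The function $\overline h-\underline h$ is nonnegative,
subharmonic and zero a.e. By the mean value inequality it vanishes everywhere.
So $h_j$ converges locally uniformly to a harmonic function. By the growth
bound in \eqref{growth} this function is affine, which contradicts the
normalization in \eqref{growth}.

Thus $\varphi$ is affine, and by Proposition \ref{p:flat} it is a constant $a$.
Since $d$ is $1$-Lipschitz, $u\leq g(x_n-a)$. Lemmas \ref{l:slide} and
\ref{l:radial} give the opposite inequality as $\rho\to+\infty$. The assertion
about $W$ is \eqref{well}.
\end{proof}

\section{Serrin's overdetermined problem}

We now drop the monotonicity assumption.

\begin{proof}[Proof of Theorem \ref{t:epi}]
After a translation, $\Omega\subset\{x_n>0\}$. Since $\Omega$ is an epigraph,
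Proposition \ref{p:planes} applies with $\lambda_0=+\infty$. By Corollary
\ref{c:mono}, $u_n>0$ in $\Omega$. The conclusion follows from Theorem
\ref{t:mono}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ball} and Theorem \ref{t:convex} (i)]
In both cases, up to isometry, $\Omega=\R^{n-k}\times\Omega'$, where
$1\leq k\leq n$ and the convex hull of $\Omega'\subset\R^k$ contains no line. In
Theorem \ref{t:ball} we have $k=n\geq2$. We show that $\Omega'$ is a ball, or
that $k=1$ and $\Omega'$ is a half line.

The closed convex hull of $\Omega'$ has a pointed recession cone. So we can
choose coordinates in $\R^k$ such that $\inf_{\Omega'}x_n=0$ and
$\overline{\Omega'}\cap\{x_n\leq\lambda\}$ is compact for every $\lambda$. As in
\cite{Se}, let $\lambda_0\in(0,+\infty]$ be the first value of $\lambda$ at which
one of the following happens:
\begin{itemize}
\item the reflection of the cap $\Omega'\cap\{x_n<\lambda\}$ is internally
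tangent to $\partial\Omega'$ at a point outside the plane $\{x_n=\lambda\}$;
\item this plane is orthogonal to $\partial\Omega'$ at some point.
\end{itemize}
For $\lambda<\lambda_0$ the reflected cap lies in $\Omega'$. Hence Proposition
\ref{p:planes} applies.

If $\lambda_0=+\infty$, then $\Omega$ is a half space by Corollary \ref{c:mono}
and Theorem \ref{t:mono}. In this case $k=1$.

If $\lambda_0<+\infty$, then $u\leq u^{\lambda_0}$ in $\{x_n<\lambda_0\}$ by
continuity. Serrin's argument at the critical position is local, and so it
applies here (see \cite{Se} and \cite[Section 8.3]{PS}). By the Hopf lemma in
the first case, and by the corner lemma in the second, $u=u^{\lambda_0}$ in a
component of $\Omega\cap\{x_n<\lambda_0\}$. Since $\Omega$ is connected, it is
symmetric with respect to $\{x_n=\lambda_0\}$. In particular $\Omega'$ is
bounded. We can then repeat the argument in every direction of $\R^k$. Thus
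$\Omega'$ is convex in every direction and has a plane of symmetry orthogonal
to it. So it is a ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:convex} (ii)]
There are points $p_j\in\Sigma$ at which $\Sigma$ is touched by a ball of radius
$j$ contained in $K$. Choose coordinates with $p_j=0$ and $\nu(p_j)=e_n$, and let
$u_j$ be the solution in these coordinates. On compact sets, $\Sigma$ is then
the graph of a concave function that tends to zero uniformly, and hence in the
Lipschitz norm. By Lemma \ref{l:lip}, a subsequence of $u_j$ converges to a
bounded function $U\geq0$ that vanishes in $\{x_n\leq0\}$. Passing to the limit
in \eqref{dist}, we see that
\[
\Delta U+f(U)=0\ \mbox{ in }\{x_n>0\},\qquad
U=0,\quad\partial_nU=c\ \mbox{ on }\{x_n=0\}.
\]
The results of Section 2 hold for nonnegative solutions, so $\partial_nU>0$ and
$U>0$ in $\{x_n>0\}$. By Theorem \ref{t:mono}, $U=g(x_n)$, and \eqref{well} holds
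with $\theta:=\sup U$ in place of $M$.

Let $V_\rho<\theta$ be the functions of Lemma \ref{l:radial}, constructed with
$\theta$ in place of $M$. Since $u_j\to g(x_n)$, we have $u>V_\rho(\cdot-z)$ on
$\overline{B_\rho(z)}$ for some $z\in Z_\rho$. The set $Z_\rho$ is connected,
because it is the complement of a closed convex set that is not a slab. By the
sliding argument at the beginning of Section 4, $u>V_\rho(\cdot-z)$ on
$\overline{B_\rho(z)}$ for every $z\in Z_\rho$.

Fix $p\in\Sigma$. By convexity of $K$, the half space
$\Pi=\{(x-p)\cdot\nu(p)>0\}$ lies in $\Omega$. Using balls in $\Pi$ tangent at
$p$ and letting $\rho\to+\infty$, we get $u\geq g((x-p)\cdot\nu(p))$ in $\Pi$.
Both sides vanish at $p$ and have normal derivative $c$ there. By the Hopf
lemma they coincide in $\Pi$. Hence $u=0$ on $\partial\Pi$, and $\Omega=\Pi$
because $\Omega$ is connected.
\end{proof}

\begin{thebibliography}{99}

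\bibitem{Ag} S. Agmon, On positive solutions of elliptic equations with periodic
coefficients in $\R^n$, spectral results and extensions to elliptic operators on
Riemannian manifolds, in {\em Differential Equations (Birmingham, 1983)},
North-Holland, 1984, 7--17.

\bibitem{AC} L. Ambrosio and X. Cabr\'e, Entire solutions of semilinear elliptic
equations in $\R^3$ and a conjecture of De Giorgi, {\em J. Amer. Math. Soc.} 13
(2000), 725--739.

\bibitem{BCN0} H. Berestycki, L. Caffarelli and L. Nirenberg, Uniform estimates
for regularization of free boundary problems, in {\em Analysis and Partial
Differential Equations}, Dekker, 1990, 567--619.

\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, Monotonicity for
elliptic equations in unbounded Lipschitz domains, {\em Comm. Pure Appl. Math.}
50 (1997), 1089--1111.

\bibitem{BF} N. Beuvin and A. Farina, Serrin's overdetermined problems on
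epigraphs, arXiv:2502.04812.

\bibitem{BFS} N. Beuvin, A. Farina and B. Sciunzi, Monotonicity for solutions to
semilinear problems in epigraphs, preprint, 2025.

\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda, Una maggiorazione a
priori relativa alle ipersuperfici minimali non parametriche, {\em Arch. Rational
Mech. Anal.} 32 (1969), 255--267.

\bibitem{Da} E. N. Dancer, Some notes on the method of moving planes, {\em Bull.
Austral. Math. Soc.} 46 (1992), 425--434.

\bibitem{DS} D. De Silva, Free boundary regularity for a problem with right hand
side, {\em Interfaces Free Bound.} 13 (2011), 223--238.

\bibitem{DPW} M. del Pino, F. Pacard and J. Wei, Serrin's overdetermined problem
and constant mean curvature surfaces, {\em Duke Math. J.} 164 (2015), 2643--2722.

\bibitem{EK} M. Eichmair and T. Koerber, Weakly stable solutions of Serrin's
problem, arXiv:2608.19986.

\bibitem{FV} A. Farina and E. Valdinoci, Flattening results for elliptic PDEs in
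unbounded domains with applications to overdetermined problems, {\em Arch.
Ration. Mech. Anal.} 195 (2010), 1025--1058.

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary
problems, {\em Ann. Scuola Norm. Sup. Pisa} (4) 4 (1977), 373--391.

\bibitem{Ko} N. Korevaar, An easy proof of the interior gradient bound for
solutions to the prescribed mean curvature equation, {\em Proc. Sympos. Pure
Math.} 45, Part 2 (1986), 81--89.

\bibitem{Lee} S. Lee, A half-space theorem for the Allen--Cahn equation in all
dimensions, arXiv:2610.15014.

\bibitem{Li} G. M. Lieberman, {\em Oblique Derivative Problems for Elliptic
Equations}, World Scientific, 2013.

\bibitem{Mo} L. Modica, A gradient bound and a Liouville theorem for nonlinear
Poisson equations, {\em Comm. Pure Appl. Math.} 38 (1985), 679--684.

\bibitem{PS} P. Pucci and J. Serrin, {\em The Maximum Principle}, Birkh\"auser,
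2007.

\bibitem{RRS1} A. Ros, D. Ruiz and P. Sicbaldi, A rigidity result for
overdetermined elliptic problems in the plane, {\em Comm. Pure Appl. Math.} 70
(2017), 1223--1252.

\bibitem{RRS2} A. Ros, D. Ruiz and P. Sicbaldi, Solutions to overdetermined
elliptic problems in nontrivial exterior domains, {\em J. Eur. Math. Soc.} 22
(2020), 253--281.

\bibitem{RSW} D. Ruiz, P. Sicbaldi and J. Wu, Modica type estimates and curvature
results for overdetermined elliptic problems, arXiv:2306.03658.

\bibitem{Sa} O. Savin, Regularity of flat level sets in phase transitions, {\em
Ann. of Math.} 169 (2009), 41--78.

\bibitem{Se} J. Serrin, A symmetry problem in potential theory, {\em Arch.
Rational Mech. Anal.} 43 (1971), 304--318.

\bibitem{Si} P. Sicbaldi, New extremal domains for the first eigenvalue of the
Laplacian in flat tori, {\em Calc. Var. Partial Differential Equations} 37
(2010), 329--344.

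\bibitem{SZ} P. Sternberg and K. Zumbrun, A Poincar\'e inequality with
applications to volume-constrained area-minimizing surfaces, {\em J. Reine Angew.
Math.} 503 (1998), 63--85.

\bibitem{WW} K. Wang and J. Wei, On Serrin's overdetermined problem and a
conjecture of Berestycki, Caffarelli and Nirenberg, arXiv:1502.04680.

\end{thebibliography}

\end{document}
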